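\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=\textup{(\roman*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{case}{Case}

\newcommand{\cof}{\operatorname{cof}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\Ult}{\mathrm{Ult}(\mathrm{V},D)}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\GCH}{\mathrm{GCH}}
\newcommand{\fin}[1]{\square^{\mathrm{fin}}_{#1,D}}
\newcommand{\Set}[2]{\{{#1}\mid{#2}\}}
\newcommand{\seq}[2]{\langle{#1}\mid{#2}\rangle}

\title{Fresh sets and the universality of regular ultrapowers}
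\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in $\ZFC$ that, if $D$ is a regular ultrafilter on a regular cardinal $\lambda$, then the ultrapower by $D$ of every structure in a language of size at most $\lambda$ is $\lambda^{++}$-universal. This settles Conjecture 19 of Chang and Keisler at all regular cardinals, and it yields their Conjecture 18 at every regular $\lambda$ with $2^\lambda=\lambda^+$. The proof uses a coherent matrix to construct a set that is fresh over the ultrapower and has pseudofinite initial segments. At a singular cardinal $\lambda$, the same construction can be carried out from a $\square_\lambda$-sequence, with no assumption on cardinal arithmetic. Consequently, any failure of Conjecture 19 implies the existence of an inner model with a Woodin cardinal.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the question of which structures can be embedded into an ultrapower by a regular ultrafilter. Given an infinite cardinal $\lambda$, a filter $D$ on a set $I$ is \emph{$\lambda$-regular} if there is a sequence $\seq{X_\gamma}{\gamma<\lambda}$ of elements of $D$ such that $\Set{\gamma<\lambda}{i\in X_\gamma}$ is finite for all $i\in I$. It is \emph{regular} if it is $|I|$-regular. A structure $M$ is \emph{$\kappa$-universal} if every structure of cardinality less than $\kappa$ that is elementarily equivalent to $M$ embeds elementarily into $M$.

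Let $D$ be a regular ultrafilter on $\lambda$ and consider structures in a language of size at most $\lambda$. A classical theorem of Keisler says that their ultrapowers by $D$ are $\lambda^+$-universal (see \cite[Theorem 4.3.12]{CK}). The list of open problems in the book of Chang and Keisler \cite{CK} contains the following two statements about these ultrapowers.
\begin{itemize}
 \item \emph{Conjecture 18.} If $M$ and $N$ are elementarily equivalent structures of cardinality at most $\lambda$, then $M^\lambda/D$ and $N^\lambda/D$ are isomorphic.
 \item \emph{Conjecture 19.} If $M$ is an infinite structure, then $M^\lambda/D$ is $\lambda^{++}$-universal.
\end{itemize}
By a result of Shelah \cite{Sh92}, the first statement can already fail for $\lambda=\omega$ when the continuum is large, and it is therefore usually studied under the assumption $2^\lambda=\lambda^+$. Kennedy and Shelah isolated the combinatorial content of the second statement.

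\begin{definition}[Kennedy--Shelah]\label{def:fin}
Let $\lambda$ be an infinite cardinal and let $D$ be a filter on a set $I$. The principle $\fin{\lambda}$ asserts that there are natural numbers $\seq{n_i}{i\in I}$ and sets $\seq{u^i_\alpha}{i\in I,\ \alpha<\lambda^+}$ with the following properties:
\begin{enumerate}
 \item $u^i_\alpha\subseteq\alpha$ and $|u^i_\alpha|<n_i$.
 \item If $\beta\in u^i_\alpha$, then $u^i_\beta=u^i_\alpha\cap\beta$.
 \item If $\beta<\alpha<\lambda^+$, then $\Set{i\in I}{\beta\in u^i_\alpha}\in D$.
\end{enumerate}
\end{definition}

\begin{theorem}[Kennedy--Shelah, \cite{KS02,KS04}]\label{thm:KS}
If $D$ is a regular ultrafilter on $\lambda$, then $\fin{\lambda}$ holds if and only if $M^\lambda/D$ is $\lambda^{++}$-universal for every structure $M$ in a language of size at most $\lambda$.
\end{theorem}

In \cite{KS02}, the principle $\fin{\lambda}$ is derived for all regular filters $D$ on $\lambda$ from the transfer property $(\aleph_1,\aleph_0)\rightarrow(\lambda^+,\lambda)$. This covers the case $\lambda^{<\lambda}=\lambda$ and the case of a singular strong limit cardinal $\lambda$ at which $\square_\lambda$ holds. In the opposite direction, Kennedy, Shelah and V\"a\"an\"anen \cite{KSV08} refuted both conjectures at many singular cardinals above a strongly compact cardinal.

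The situation at regular cardinals remained open. Mitchell \cite{Mi72} showed that the transfer property can fail for $\lambda=\aleph_1$, so the argument of \cite{KS02} is not available in $\ZFC$. Kennedy, Shelah and V\"a\"an\"anen \cite{KSV15} proved $\fin{\lambda}$ for uncountable regular $\lambda$ and a special class of regular filters, which they call \emph{doubly$^+$ regular}. They also showed that $2^\lambda=\lambda^+$ implies the existence of regular ultrafilters outside this class. They asked whether the principle can fail at a regular cardinal, and \cite[Conjecture 2]{KSV15} predicts a property that every regular ultrafilter on $\aleph_1$ violating it must have. Our main result shows that such ultrafilters do not exist.

\begin{theorem}\label{thm:regular}
If $\lambda$ is an infinite regular cardinal and $D$ is a $\lambda$-regular ultrafilter, then $\fin{\lambda}$ holds.
\end{theorem}

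The proof uses the maximality of $D$, and it does not address the corresponding question for arbitrary regular filters. At singular cardinals, it shows that the known derivation of the principle from $\square_\lambda$ needs no cardinal arithmetic when $D$ is an ultrafilter.

\begin{theorem}\label{thm:singular}
If $\lambda$ is a singular cardinal, $\square_\lambda$ holds and $D$ is a $\lambda$-regular ultrafilter, then $\fin{\lambda}$ holds.
\end{theorem}

Through the arguments of \cite{KS02}, these results have the following model-theoretic consequences.

\begin{theorem}\label{thm:models}
Let $\lambda$ be an infinite cardinal such that either $\lambda$ is regular or $\square_\lambda$ holds. Let $D$ be a $\lambda$-regular ultrafilter on a set $I$ and let $\mathcal{L}$ be a language of size at most $\lambda$.
\begin{enumerate}
 \item If $M_i$ and $N_i$ are elementarily equivalent $\mathcal{L}$-structures for all $i\in I$, then the second player has a winning strategy in the Ehrenfeucht--Fra\"iss\'e game of length $\lambda^+$ on $\prod_{i\in I}M_i/D$ and $\prod_{i\in I}N_i/D$.
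 \item If $M$ is an $\mathcal{L}$-structure, then $M^I/D$ is $\lambda^{++}$-universal.
 \item Assume that $|I|=\lambda$ and $2^\lambda=\lambda^+$. If $M$ and $N$ are elementarily equivalent $\mathcal{L}$-structures of cardinality at most $\lambda^+$, then $M^I/D$ and $N^I/D$ are isomorphic.
\end{enumerate}
\end{theorem}

It was known that a failure of Conjecture 19 at a singular strong limit cardinal requires large cardinals (see the introduction of \cite{KSV15}). We can now extend this to all cardinals.

\begin{corollary}\label{cor:woodin}
If there is no inner model with a Woodin cardinal, then Conjecture 19 holds for every regular ultrafilter on every infinite cardinal.
\end{corollary}

By Theorem \ref{thm:models}, Conjecture 19 is true at all cardinals below $\aleph_\omega$. A variation of the counterexample of \cite{KSV08} shows that this bound cannot be raised. The hypothesis of the next result is consistent relative to large cardinals by \cite{LMS}.

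\begin{proposition}\label{prop:chang}
If $\aleph_\omega$ is a strong limit cardinal and $(\aleph_{\omega+1},\aleph_\omega)\twoheadrightarrow(\aleph_1,\aleph_0)$ holds, then Conjecture 19 fails for some regular ultrafilter on $\aleph_\omega$.
\end{proposition}

Our approach comes from the work of L\"ucke and M\"uller \cite{LM} on measurable ultrapowers. They study sets that are \emph{fresh} in the sense of Hamkins (see \cite{Ha01}), that is, sets that lie outside the ultrapower although all their proper initial segments lie inside it. In \cite[Section 3]{LM}, they obtain such a set by evaluating an indexed square matrix at a nonstandard column. In \cite[Sections 4 and 5]{LM}, they build an increasing sequence of functions along a square sequence and use it to produce further fresh sets, including ones with small initial segments.

We view $\fin{\lambda}$ as asking for a fresh set with pseudofinite initial segments. A single column of a coherent matrix is too large for this purpose. We therefore use pseudofinitely many columns at once, and we let a sequence of functions built along the matrix select few ordinals from each of them. The difficulty is that coherence is only guaranteed in a final segment of the columns that is not internal. The new ingredient that overcomes this is the case distinction in the proof of Theorem \ref{thm:cover}.

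\section{Finite squares and fresh sets}

Given an ultrafilter $D$ on a set $I$, we write $\Ult$ for the ultrapower of the universe and $j$ for the associated elementary embedding. This ultrapower will be ill-founded. We identify each of its elements with the collection of its members in the sense of $\Ult$, and we call the collections that arise in this way \emph{internal}. An internal set is \emph{pseudofinite} if it is finite in the sense of $\Ult$. By \L o\'s's Theorem, every non-empty pseudofinite subset of an internal linear order has a largest element.

\begin{definition}
Let $D$ be an ultrafilter and let $\lambda$ be an infinite cardinal. A \emph{coherent cover of $\lambda^+$ in $\Ult$} is a sequence $\seq{c_\alpha}{\alpha<\lambda^+}$ of internal sets with the following properties:
\begin{enumerate}
 \item $c_\alpha\subseteq j(\alpha)$ for all $\alpha<\lambda^+$.
 \item There is $n\in j(\omega)$ such that $|c_\alpha|\leq n$ holds in $\Ult$ for all $\alpha<\lambda^+$.
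 \item If $\beta<\alpha<\lambda^+$, then $j(\beta)\in c_\alpha$ and $c_\beta=c_\alpha\cap j(\beta)$.
\end{enumerate}
\end{definition}

If $|I|=\lambda$, then $j[\lambda^+]$ is cofinal in $j(\lambda^+)$. In this case, the union $C$ of a coherent cover is unbounded in $j(\lambda^+)$ and $C\cap a$ is pseudofinite for every $a<j(\lambda^+)$. No internal set has both properties, because $j(\lambda^+)$ has uncountable cofinality in $\Ult$. Hence $C$ is fresh over $\Ult$.

\begin{proposition}\label{prop:cover}
Let $D$ be an ultrafilter on a set $I$ and let $\lambda$ be an infinite cardinal. Then $\fin{\lambda}$ holds if and only if there is a coherent cover of $\lambda^+$ in $\Ult$.
\end{proposition}

\begin{proof}
If the sets $u^i_\alpha$ witness $\fin{\lambda}$, then the sets $c_\alpha=[i\mapsto u^i_\alpha]_D$ form a coherent cover.

Conversely, let $\seq{c_\alpha}{\alpha<\lambda^+}$ be a coherent cover whose cardinalities are bounded by $[i\mapsto k_i]_D$, where $k_i<\omega$ for all $i\in I$. Choose sets $v^i_\alpha\subseteq\alpha$ with $|v^i_\alpha|\leq k_i$ and $c_\alpha=[i\mapsto v^i_\alpha]_D$. Put $n_i=k_i+1$ and
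\[
 u^i_\alpha=\Set{\beta\in v^i_\alpha}{v^i_\beta=v^i_\alpha\cap\beta}.
\]
Clause (i) of Definition \ref{def:fin} is clear, and clause (iii) follows from \L o\'s's Theorem. If $\beta\in u^i_\alpha$ and $\gamma<\beta$, then $v^i_\beta\cap(\gamma+1)=v^i_\alpha\cap(\gamma+1)$, and hence $\gamma\in u^i_\beta$ if and only if $\gamma\in u^i_\alpha$. This proves clause (ii).
\end{proof}

\section{Coherent matrices}

In our argument, the following objects play the role that indexed square sequences play in \cite{LM}.

\begin{definition}\label{def:matrix}
Let $\lambda$ be an infinite cardinal of cofinality $\theta$. A \emph{coherent $\lambda$-matrix} consists of a sequence $\seq{\lambda_\xi}{\xi<\theta}$ of infinite regular cardinals less than or equal to $\lambda$ and a matrix $\seq{A_{\alpha,\xi}}{\alpha<\lambda^+,\ \xi<\theta}$ with the following properties:
\begin{enumerate}
 \item $A_{\alpha,\xi}\subseteq\alpha$ and $|A_{\alpha,\xi}|<\lambda_\xi$.
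 \item If $\beta<\alpha<\lambda^+$, then $A_{\alpha,\xi}\cap(\beta+1)=A_{\beta,\xi}\cup\{\beta\}$ holds for all sufficiently large $\xi<\theta$.
\end{enumerate}
\end{definition}

Matrices of this kind are well known. For regular $\lambda$, they can be read off from Todor\v{c}evi\'c's function $\rho$ on $\lambda^+$ (see \cite[Chapter 9]{To07}). For singular $\lambda$, their construction from $\square_\lambda$ goes back to work of Jensen and Shelah on two-cardinal transfer (see \cite{Je72,Sh89}). We include a proof of the exact statement that we need. Its second half follows the pattern of the recursions in \cite[Sections 4 and 5]{LM}.

\begin{lemma}\label{lem:matrix}
Let $\lambda$ be an infinite cardinal. If $\lambda$ is regular or $\square_\lambda$ holds, then there is a coherent $\lambda$-matrix.
\end{lemma}

\begin{proof}
Set $\theta=\cof(\lambda)$. We define the sets $A_{\alpha,\xi}$ by recursion on $\alpha$. Let $A_{0,\xi}=\emptyset$ and $A_{\alpha+1,\xi}=A_{\alpha,\xi}\cup\{\alpha\}$. These steps preserve both requirements of Definition \ref{def:matrix}.

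At a limit ordinal $\alpha$, we will choose a cofinal subset $E$ of $\alpha$ and ordinals $\seq{\zeta_\beta}{\beta\in E}$ below $\theta$ such that
\begin{equation}\label{eq:compatible}
 A_{\beta,\xi}=A_{\gamma,\xi}\cap\beta\quad\text{for all $\beta<\gamma$ in $E$ and all $\xi\geq\max\{\zeta_\beta,\zeta_\gamma\}$.}
\end{equation}
We then set\begin{equation}\label{eq:union}
 A_{\alpha,\xi}=\bigcup\Set{A_{\beta,\xi}}{\beta\in E,\ \zeta_\beta\leq\xi}.
\end{equation}
By \eqref{eq:compatible}, this definition gives
\begin{equation}\label{eq:restrict}
 A_{\alpha,\xi}\cap\beta=A_{\beta,\xi}\quad\text{for all $\beta\in E$ and all $\xi\geq\zeta_\beta$.}
\end{equation}
Since $E$ is cofinal in $\alpha$, clause (ii) of Definition \ref{def:matrix} at $\alpha$ follows from \eqref{eq:restrict} and the induction hypothesis. It remains to choose $E$ and the ordinals $\zeta_\beta$ so that clause (i) is preserved as well.

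\setcounter{case}{0}
\begin{case}
$\lambda$ is regular.
\end{case}

Put $\lambda_\xi=\lambda$ for all $\xi<\lambda$. Given a limit ordinal $\alpha<\lambda^+$, let $\seq{\beta_\nu}{\nu<\cof(\alpha)}$ be the increasing enumeration of a cofinal subset $E$ of $\alpha$. Every $\nu<\cof(\alpha)$ is smaller than $\lambda$. By the induction hypothesis and the regularity of $\lambda$, there is $\zeta_{\beta_\nu}\in[\nu,\lambda)$ such that $A_{\beta_\mu,\xi}=A_{\beta_\nu,\xi}\cap\beta_\mu$ for all $\mu<\nu$ and all $\xi\geq\zeta_{\beta_\nu}$. Then \eqref{eq:compatible} holds. Only ordinals $\beta_\nu$ with $\nu\leq\xi$ contribute to the union in \eqref{eq:union}, and therefore $|A_{\alpha,\xi}|<\lambda$.

\begin{case}
$\lambda$ is singular.
\end{case}

Let $\seq{\lambda_\xi}{\xi<\theta}$ be an increasing sequence of uncountable regular cardinals that is cofinal in $\lambda$. Since $\lambda$ is singular and $\square_\lambda$ holds, we can assign to each limit ordinal $\alpha<\lambda^+$ a closed unbounded set $C_\alpha\subseteq\alpha$ of order type \emph{less than} $\lambda$ such that $C_\beta=C_\alpha\cap\beta$ for all $\beta\in\Lim(C_\alpha)$ (see \cite[Lemma 4.2]{LM}). Here $\Lim(C_\alpha)$ is the set of limit points of $C_\alpha$ below $\alpha$. Let $\xi_\alpha$ be the least $\xi$ with $\otp(C_\alpha)<\lambda_\xi$. Then $\xi_\beta\leq\xi_\alpha$ for all $\beta\in\Lim(C_\alpha)$. We add the following statement about limit ordinals $\alpha$ to the induction hypothesis:
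\begin{equation}\label{eq:square}
 A_{\alpha,\xi}\cap\beta=A_{\beta,\xi}\quad\text{for all $\beta\in\Lim(C_\alpha)$ and all $\xi\geq\xi_\alpha$.}
\end{equation}

First, assume that $\Lim(C_\alpha)$ is unbounded in $\alpha$. Let $E=\Lim(C_\alpha)$ and $\zeta_\beta=\xi_\alpha$ for all $\beta\in E$. If $\beta<\gamma$ are in $E$, then $\beta\in\Lim(C_\gamma)$ and $\xi_\gamma\leq\xi_\alpha$, so \eqref{eq:compatible} follows from \eqref{eq:square} at $\gamma$. The union in \eqref{eq:union} is empty for $\xi<\xi_\alpha$ and has fewer than $\lambda_\xi$ terms otherwise. Hence $|A_{\alpha,\xi}|<\lambda_\xi$. Moreover, \eqref{eq:square} at $\alpha$ is the same statement as \eqref{eq:restrict}.

Now, assume that $\Lim(C_\alpha)$ is bounded in $\alpha$. Then $\cof(\alpha)=\omega$. Let $\beta_0$ be the largest element of $\Lim(C_\alpha)\cup\{0\}$ and extend it to the increasing enumeration $\seq{\beta_n}{n<\omega}$ of a cofinal subset $E$ of $\alpha$. Set $\zeta_{\beta_0}=0$. For $n>0$, choose $\zeta_{\beta_n}<\theta$ such that $A_{\beta_m,\xi}=A_{\beta_n,\xi}\cap\beta_m$ for all $m<n$ and all $\xi\geq\zeta_{\beta_n}$. Then \eqref{eq:compatible} holds. The union in \eqref{eq:union} has countably many terms, so $|A_{\alpha,\xi}|<\lambda_\xi$. By \eqref{eq:restrict}, we have $A_{\alpha,\xi}\cap\beta_0=A_{\beta_0,\xi}$ for all $\xi<\theta$. Any other element of $\Lim(C_\alpha)$ lies in $\Lim(C_{\beta_0})$, and for these elements \eqref{eq:square} at $\alpha$ follows from \eqref{eq:square} at $\beta_0$.
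\end{proof}

\section{Fresh sets with pseudofinite initial segments}

In this section, we turn a coherent matrix into a coherent cover. Fix an infinite cardinal $\lambda$ of cofinality $\theta$ and a coherent $\lambda$-matrix, with the notation of Definition \ref{def:matrix}. Set
\[
 P=\Set{(\xi,\eta)}{\xi<\theta,\ \eta<\lambda_\xi}\quad\text{and}\quad\Pi=\prod_{\xi<\theta}\lambda_\xi.
\]
For $f\in\Pi$, we let
\[
 R(f)=\Set{(\xi,\eta)\in P}{\eta<f(\xi)}
\]
denote the region below the graph of $f$.

The next lemma labels larger and larger regions with ordinals in an eventually coherent way. It leaves us free to prescribe, through a function $F$, which of the points that are still unlabelled at stage $\beta$ will receive the label $\beta$.

\begin{lemma}\label{lem:labels}
For every function $F\colon\Pi\to\Pi$, there are elements $\seq{g_\alpha}{\alpha<\lambda^+}$ of $\Pi$ and functions $\seq{\varphi_\alpha\colon R(g_\alpha)\to\alpha}{\alpha<\lambda^+}$ with the following property. Whenever $\beta<\alpha<\lambda^+$, there is $\zeta<\theta$ such that the following statements hold for all $p\in P$ whose first coordinate is at least $\zeta$:
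\begin{enumerate}[label=\textup{(\alph*)}]
 \item If $p\in R(g_\beta)$, then $p\in R(g_\alpha)$ and $\varphi_\alpha(p)=\varphi_\beta(p)<\beta$.
 \item If $p\in R(g_\alpha)\setminus R(g_\beta)$, then $\varphi_\alpha(p)\geq\beta$.
 \item If $p\in R(F(g_\beta))\setminus R(g_\beta)$, then $p\in R(g_\alpha)$ and $\varphi_\alpha(p)=\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By recursion on $\alpha<\lambda^+$, define
\[
 g_\alpha(\xi)=\sup\Set{f_\gamma(\xi)}{\gamma\in A_{\alpha,\xi}}\quad\text{and}\quad f_\alpha=F(g_\alpha).
\]
We have $g_\alpha\in\Pi$, because $\lambda_\xi$ is regular and $|A_{\alpha,\xi}|<\lambda_\xi$. A point $(\xi,\eta)$ of $P$ belongs to $R(g_\alpha)$ exactly if $\eta<f_\gamma(\xi)$ for some $\gamma\in A_{\alpha,\xi}$. We let $\varphi_\alpha(\xi,\eta)$ be the least such $\gamma$.

Given $\beta<\alpha$, choose $\zeta<\theta$ with $A_{\alpha,\xi}\cap(\beta+1)=A_{\beta,\xi}\cup\{\beta\}$ for all $\xi\geq\zeta$, and let $p=(\xi,\eta)\in P$ with $\xi\geq\zeta$. Statement (a) holds because $A_{\beta,\xi}$ is an initial segment of $A_{\alpha,\xi}$. If $p\notin R(g_\beta)$, then no $\gamma\in A_{\alpha,\xi}\cap\beta$ satisfies $\eta<f_\gamma(\xi)$. This gives (b). Since $\beta\in A_{\alpha,\xi}$, it also gives (c).
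\end{proof}

We can now prove the central result of the paper.

\begin{theorem}\label{thm:cover}
Let $\lambda$ be an infinite cardinal and let $D$ be a $\lambda$-regular ultrafilter on a set $I$. If there is a coherent $\lambda$-matrix, then there is a coherent cover of $\lambda^+$ in $\Ult$.
\end{theorem}

\begin{proof}
Since $|P|\leq\lambda$, there is a family $\seq{X_p}{p\in P}$ of elements of $D$ such that $\Set{p\in P}{i\in X_p}$ is finite for all $i\in I$. Then
\[
 x=[i\mapsto\Set{p\in P}{i\in X_p}]_D
\]
is a pseudofinite set with $j[P]\subseteq x\subseteq j(P)$. For $f\in\Pi$, let $x_f$ denote the internal set $x\cap j(R(f))$. Define
\[
 T=\bigcup\Set{x_f}{f\in\Pi}.
\]
This is a subset of $x$ that need not be internal.

Order $P$ lexicographically, comparing first coordinates first, and give $j(P)$ the induced internal linear order. We call a point of $j(P)$ \emph{high} if its first coordinate is greater than $j(\xi)$ for every $\xi<\theta$. The high points form a final segment of $j(P)$.

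\begin{claim*}
For every $g\in\Pi$, the set $T\setminus x_g$ contains a high point.
\end{claim*}

\begin{proof}[Proof of the Claim]
Let $G\subseteq P$ be the graph of $g$, and define $f\in\Pi$ by $f(\xi)=g(\xi)+1$. Then $G\subseteq R(f)\setminus R(g)$, and hence $x\cap j(G)\subseteq T\setminus x_g$. The set $x\cap j(G)$ is pseudofinite and contains the point $j((\xi,g(\xi)))$ for every $\xi<\theta$. Since $\theta$ is a limit ordinal, the largest element of this set is high.
\end{proof}

In each of the two cases below, we will specify a function $F\colon\Pi\to\Pi$ and apply Lemma \ref{lem:labels} to it. For the resulting objects $g_\alpha$ and $\varphi_\alpha$, we write $y_\alpha=x_{g_\alpha}\subseteq T$, and we let $\psi_\alpha\colon y_\alpha\to j(\alpha)$ be the restriction of $j(\varphi_\alpha)$ to $y_\alpha$. This function is internal. The first coordinate of a high point exceeds $j(\zeta)$ for every $\zeta<\theta$. Therefore the elementarity of $j$ yields the following statements for all $\beta<\alpha<\lambda^+$ and all high points $q$:
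\begin{enumerate}[label=(\Alph*)]
 \item If $q\in y_\beta$, then $q\in y_\alpha$ and $\psi_\alpha(q)=\psi_\beta(q)<j(\beta)$.
 \item If $q\in y_\alpha\setminus y_\beta$, then $\psi_\alpha(q)\geq j(\beta)$.
 \item If $q\in x_{F(g_\beta)}\setminus y_\beta$, then $q\in y_\alpha$ and $\psi_\alpha(q)=j(\beta)$.
\end{enumerate}
In both cases, the set $c_\alpha$ will be the image of an internal subset of $x$ under an internal function with values in $j(\alpha)$. So $c_\alpha$ will be an internal subset of $j(\alpha)$ with $|c_\alpha|\leq|x|$ in $\Ult$. It will then suffice to show that $j(\beta)\in c_\alpha$ and $c_\beta=c_\alpha\cap j(\beta)$ for all $\beta<\alpha<\lambda^+$.

\setcounter{case}{0}
\begin{case}
There is a high point $p$ such that, for every $g\in\Pi$, the set $T\setminus x_g$ contains a point $q\geq p$.
\end{case}

Fix such a point $p$. By the definition of $T$, we can choose $F$ so that $x_{F(g)}\setminus x_g$ contains a point $q\geq p$ for every $g\in\Pi$. Define
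\[
 c_\alpha=\Set{\psi_\alpha(q)}{q\in y_\alpha,\ q\geq p}.
\]
Let $\beta<\alpha<\lambda^+$. Since all points $q\geq p$ are high, statements (A) and (B) show that $c_\alpha\cap j(\beta)=c_\beta$. By the choice of $F$, there is a point $q\geq p$ in $x_{F(g_\beta)}\setminus y_\beta$. Statement (C) then shows that $q\in y_\alpha$ and $j(\beta)=\psi_\alpha(q)\in c_\alpha$.

\begin{case}
For every high point $p$, there is $h\in\Pi$ such that every point $q\geq p$ of $T$ belongs to $x_h$.
\end{case}

\begin{claim*}
For every $g\in\Pi$, the set $T\setminus x_g$ has a largest element, and this element is high.
\end{claim*}

\begin{proof}[Proof of the Claim]
By the previous claim, there is a high point $p\in T\setminus x_g$. Let $h\in\Pi$ be given by the case assumption for $p$. Since $x_h\subseteq T$, we have
\[
 \Set{q\in T\setminus x_g}{q\geq p}=\Set{q\in x_h\setminus x_g}{q\geq p}.
\]
The set on the right is pseudofinite and contains $p$. Its largest element is high, and it is also the largest element of $T\setminus x_g$.
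\end{proof}

Choose $F$ so that $\max(T\setminus x_g)\in x_{F(g)}$ for every $g\in\Pi$. For $\alpha<\lambda^+$, set $m_\alpha=\max(T\setminus y_\alpha)$ and define an internal function $s_\alpha\colon y_\alpha\to j(\alpha)$ by
\[
 s_\alpha(q)=\max\Set{\psi_\alpha(r)}{r\in y_\alpha,\ r\geq q}.
\]
We now put
\[
 c_\alpha=\Set{s_\alpha(q)}{q\in y_\alpha,\ q>m_\alpha}.
\]
This set is internal, because it is defined in $\Ult$ from the parameters $y_\alpha$, $\psi_\alpha$ and $m_\alpha$.

Let $\beta<\alpha<\lambda^+$. Every point $q>m_\beta$ of $T$ is high and belongs to $y_\beta$. By (A), the three sets $T$, $y_\beta$ and $y_\alpha$ therefore contain the same points above $m_\beta$, and $\psi_\alpha(q)=\psi_\beta(q)<j(\beta)$ holds for all these points. The point $m_\beta$ itself is a high element of $x_{F(g_\beta)}\setminus y_\beta$. Hence (C) shows that $m_\beta\in y_\alpha$ and $\psi_\alpha(m_\beta)=j(\beta)$. In particular, all points $q\geq m_\beta$ of $T$ belong to $y_\alpha$, and thus $m_\alpha<m_\beta$.

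These observations give the following information about $s_\alpha(q)$ for $q\in y_\alpha$:
\begin{itemize}
 \item If $q>m_\beta$, then $q\in y_\beta$ and $s_\alpha(q)=s_\beta(q)<j(\beta)$.
 \item If $q=m_\beta$, then $s_\alpha(q)=j(\beta)$.
 \item If $q<m_\beta$, then $s_\alpha(q)\geq\psi_\alpha(m_\beta)=j(\beta)$.
\end{itemize}
Since $m_\alpha<m_\beta$, it follows that $j(\beta)=s_\alpha(m_\beta)\in c_\alpha$ and
\[
 c_\alpha\cap j(\beta)=\Set{s_\beta(q)}{q\in y_\beta,\ q>m_\beta}=c_\beta.
\]

The assumption of the second case is the negation of that of the first, so we always obtain a coherent cover.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:regular} and \ref{thm:singular}]
Under the assumptions of either theorem, Lemma \ref{lem:matrix} provides a coherent $\lambda$-matrix. Theorem \ref{thm:cover} then yields a coherent cover of $\lambda^+$ in $\Ult$, and $\fin{\lambda}$ follows by Proposition \ref{prop:cover}.
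\end{proof}

\section{Universal and isomorphic ultrapowers}

We now derive the model-theoretic results stated in the introduction. The passage from $\fin{\lambda}$ to a winning strategy is due to Kennedy and Shelah \cite{KS02}. We repeat their short argument, because we allow index sets of any size.

\begin{proof}[Proof of Theorem \ref{thm:models}]
By Theorems \ref{thm:regular} and \ref{thm:singular}, we can fix numbers $n_i$ and sets $u^i_\alpha$ that witness $\fin{\lambda}$.

(i) We show that the second player can ensure that the pairs played form a partial elementary map. Let $\mathcal{L}^*$ be a relational language with one symbol for each $\mathcal{L}$-formula, and regard all structures as $\mathcal{L}^*$-structures in the canonical way. This preserves elementary equivalence and, by \L o\'s's Theorem, commutes with ultraproducts. Since $|\mathcal{L}^*|\leq\lambda$ and $D$ is $\lambda$-regular, there are finite sets $\seq{\mathcal{L}_i\subseteq\mathcal{L}^*}{i\in I}$ such that $\Set{i\in I}{S\in\mathcal{L}_i}\in D$ for every symbol $S\in\mathcal{L}^*$. For each $i\in I$, fix a winning strategy $\sigma_i$ for the second player in the game with $n_i$ rounds on the $\mathcal{L}_i$-reducts of $M_i$ and $N_i$.

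In round $\alpha$ of the long game, the second player fixes representatives $a_\alpha\in\prod_{i\in I}M_i$ and $b_\alpha\in\prod_{i\in I}N_i$ of the two elements played. She maintains that, for every $i\in I$, the sequence
\[
 \seq{(a_\gamma(i),b_\gamma(i))}{\gamma\in u^i_\alpha\cup\{\alpha\}}
\]
is a partial run according to $\sigma_i$, in which the first player moves on the same side as in the corresponding round of the long game.

To see that this is possible, note that $u^i_\alpha$ is either empty or equal to $u^i_\beta\cup\{\beta\}$, where $\beta=\max(u^i_\alpha)$. So the pairs indexed by $u^i_\alpha$ already form such a partial run, and this run has fewer than $n_i$ rounds. Once a representative of the move of the first player in round $\alpha$ is fixed, the strategy $\sigma_i$ supplies the $i$-th coordinate of the answer.

After $\lambda^+$ rounds, let $S\in\mathcal{L}^*$ be $k$-ary and let $\gamma_1,\ldots,\gamma_k<\alpha<\lambda^+$. The set of all $i\in I$ with $S\in\mathcal{L}_i$ and $\gamma_1,\ldots,\gamma_k\in u^i_\alpha$ belongs to $D$. For each such $i$, we have
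\[
 M_i\models S(a_{\gamma_1}(i),\ldots,a_{\gamma_k}(i))\iff N_i\models S(b_{\gamma_1}(i),\ldots,b_{\gamma_k}(i)).
\]
Hence the assignment $[b_\gamma]_D\mapsto[a_\gamma]_D$ is a well-defined partial elementary map.

(ii) Let $N$ be elementarily equivalent to $M$ and of cardinality at most $\lambda^+$. Apply the above strategy with $M_i=M$ and $N_i=N$, and let the first player enumerate the image of the diagonal embedding of $N$ into $N^I/D$. Composing this embedding with the resulting partial elementary map gives an elementary embedding of $N$ into $M^I/D$.

(iii) Both ultrapowers have cardinality at most $(\lambda^+)^\lambda=\lambda^+$. If the first player enumerates all elements of both, then the above strategy produces an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:woodin}]
By Theorem \ref{thm:models}, it suffices to show that $\square_\lambda$ holds for every singular cardinal $\lambda$. This is a known consequence of our assumption. By \cite{JS13}, the core model $K$ exists and satisfies $(\lambda^+)^K=\lambda^+$, and by \cite{SZ01}, the principle $\square_\lambda$ holds in $K$. A $\square_\lambda$-sequence of $K$ is then also a $\square_\lambda$-sequence in $\mathrm{V}$.
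\end{proof}

\section{The first singular cardinal}

We finally show that Theorem \ref{thm:regular} cannot be extended to $\aleph_\omega$. As in \cite{KSV08}, the counterexample is a sum of regular ultrafilters on smaller cardinals. In place of a strongly compact cardinal, we use the principle $(\aleph_{\omega+1},\aleph_\omega)\twoheadrightarrow(\aleph_1,\aleph_0)$. It states that every structure in a countable language with domain $\aleph_{\omega+1}$ has an elementary substructure of cardinality $\aleph_1$ whose intersection with $\aleph_\omega$ is countable.

\begin{proof}[Proof of Proposition \ref{prop:chang}]
Let $U$ be a non-principal ultrafilter on $\omega$. For each $n<\omega$, let $D_n$ be an ultrafilter on $[\omega_n]^{<\omega}$ that contains the set $\Set{s}{\gamma\in s}$ for every $\gamma<\omega_n$. The set $I$ of all pairs $(n,s)$ with $n<\omega$ and $s\in[\omega_n]^{<\omega}$ has cardinality $\aleph_\omega$. Define an ultrafilter $D$ on $I$ by
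\[
 X\in D\iff\Set{n<\omega}{\Set{s}{(n,s)\in X}\in D_n}\in U.
\]
The sets $\Set{(n,s)\in I}{\gamma\in s}$ for $\gamma<\aleph_\omega$ witness that $D$ is regular. By Theorem \ref{thm:KS}, it is enough to refute $\fin{\aleph_\omega}$.

Suppose that the sets $u^{n,s}_\alpha$ witness this principle. For $\alpha<\aleph_{\omega+1}$ and $n<\omega$, define
\[
 B_{\alpha,n}=\Set{\beta<\alpha}{\Set{s}{\beta\in u^{n,s}_\alpha}\in D_n}.
\]
Then $\alpha=\bigcup_{n<\omega}B_{\alpha,n}$, and $B_{\beta,n}=B_{\alpha,n}\cap\beta$ holds for all $\beta\in B_{\alpha,n}$. If $\gamma<\beta$ both belong to $B_{\alpha,n}$, then there is some $s$ with $\gamma,\beta\in u^{n,s}_\alpha$, and hence $|u^{n,s}_\gamma|<|u^{n,s}_\beta|$. So the functions $s\mapsto|u^{n,s}_\beta|$ for $\beta\in B_{\alpha,n}$ are pairwise distinct, which gives $|B_{\alpha,n}|\leq2^{\aleph_n}<\aleph_\omega$. We can therefore define $h_n\colon\aleph_{\omega+1}\to\aleph_\omega$ by $h_n(\beta)=\otp(B_{\beta,n})$. This function is injective on $B_{\alpha,n}$ for every $\alpha$.

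By our assumption, there is a set $Y\subseteq\aleph_{\omega+1}$ of cardinality $\aleph_1$ that is closed under all the functions $h_n$ and has countable intersection with $\aleph_\omega$. Choose $\alpha<\aleph_{\omega+1}$ with $Y\subseteq\alpha$. Then $Y\cap B_{\alpha,n}$ is uncountable for some $n<\omega$. But $h_n$ maps this set injectively into the countable set $Y\cap\aleph_\omega$, a contradiction.
\end{proof}

\section{Open questions}

Two questions about singular cardinals are suggested by our proofs.

The sets $B_{\alpha,n}$ in the last section almost form a coherent matrix. The difference is that two rows are only known to cohere on a set of columns in $U$, and not on a final segment. We do not know whether this gap can be closed, which would give a converse to Theorem \ref{thm:cover}.

\begin{question}
Let $\lambda$ be a singular strong limit cardinal such that $\fin{\lambda}$ holds for every regular ultrafilter $D$ on $\lambda$. Is there a coherent $\lambda$-matrix?
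\end{question}

Theorem \ref{thm:singular} makes no use of cardinal arithmetic. In contrast, the proof of Proposition \ref{prop:chang} relies on it to bound the size of the sets $B_{\alpha,n}$.

\begin{question}
Is it consistent that $\fin{\lambda}$ fails for a regular ultrafilter $D$ on a singular cardinal $\lambda<2^{\aleph_0}$?
\end{question}

\end{document}
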